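\documentclass[11pt,reqno]{amsart}

\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\bz}{\boldsymbol\zeta}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\supp}{supp}

\title[Global persistence of like-signed vortex rings]
{Global Persistence of Bound States of Any Number of Like-Signed Vortex Rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
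\subjclass[2020]{Primary 76B47; Secondary 35Q31, 35B35}
\keywords{Axisymmetric Euler equation, vortex rings, global persistence,
orbital stability, rearrangements}

\begin{document}

\begin{abstract}
We study $N$ thin coaxial vortex rings of the same sign for the
three-dimensional Euler equation without swirl. We prove that nearly coplanar
rings with nearly radial cores and nearly equal Kelvin--Dyson speeds travel
together for all time, with uniform control of their shapes, radii and relative
positions. The number of rings and the core profiles are arbitrary, and all
cores have comparable size. We also obtain orbitally stable traveling waves
made of $N$ rings. For $N\ge2$ these waves are not local maximizers of the
energy, because energy is gained by moving vorticity from a weaker ring to a
stronger one. This is the same-sign obstruction that Cao and Wang identified for
planar vortices. We overcome it by showing that no fluid ever passes from one
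ring to another, although shed filaments can induce velocities far larger than
the speed of the rings. The proof couples a conditional energy estimate with
two moving barriers.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

\subsection{Axisymmetric Euler dynamics and thin rings}

Let $\Pi=\{x=(r,z):r>0\}$, with $\mathrm dx=\mathrm dr\,\mathrm dz$. For an
axisymmetric flow in $\R^3$ without swirl, the azimuthal vorticity $\omega$
satisfies
\begin{equation}\label{eq:euler}
 \partial_t\Big(\frac\omega r\Big)+u\cdot\nabla\Big(\frac\omega r\Big)=0,\qquad
 u=\frac1r(-\partial_z\psi,\partial_r\psi),\qquad
 \psi(x)=\int_\Pi G(x,x')\omega(x')\dd x',
\end{equation}
where
\[
 G(x,x')=\frac{\sqrt{rr'}}{2\pi}F\Big(\frac{|x-x'|^2}{rr'}\Big),\qquad
 F(q)=\int_0^\pi\frac{\cos\vartheta\dd\vartheta}{(2-2\cos\vartheta+q)^{1/2}}.
\]
A bounded initial vorticity with compact support in $\Pi$ generates a unique
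global solution $\omega_t$. Its velocity is continuous, and its flow map
preserves $r\dd x$ and pushes $\omega_0\dd x$ forward to $\omega_t\dd x$.
The \emph{energy} and the \emph{impulse}
\[
 E(\omega)=\frac12\iint G(x,x')\omega(x)\omega(x')\dd x\dd x',\qquad
 P(\omega)=\int r^2\omega\dd x
\]
are conserved; see \cite{UY,Danchin} and the summary in \cite{GJZ}. If
$\omega_0=\sum_i\zeta_{i,0}$, we denote by $\zeta_{i,t}$ the push-forward of
$\zeta_{i,0}$, so that $\omega_t=\sum_i\zeta_{i,t}$.

For a nonnegative planar function $f$, let $f^*$ be its symmetric decreasing
rearrangement, and set
\[
 \cP(f)=\frac1{4\pi}\iint\ln\frac1{|x-x'|}f(x)f(x')\dd x\dd x',\qquad
 \cD(f)=\cP(f^*)-\cP(f)\ge0.
\]
The rearrangement $\zeta^*$ of a ring is not conserved by \eqref{eq:euler}. Its
conserved substitute is the \emph{profile of $\zeta$ at radius $R$}. This is the
radial nonincreasing function $\zeta^{(R)}$ on $\R^2$ defined by
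\[
 |\{\zeta^{(R)}>\lambda\}|=\frac1R\int_{\{R\zeta/r>\lambda\}}r\dd x
 \qquad(\lambda>0).
\]
It has the same integral as $\zeta$, and
\begin{equation}\label{eq:dilate}
 \zeta^{(R')}(x)=\frac{R'}R\,\zeta^{(R)}\Big(\sqrt{R'/R}\;x\Big).
\end{equation}

Consider $N$ thin coplanar rings with radii $r_i$, core profiles $g_i$ and
circulations $\kappa_i=\int g_i$. The classical model of Kelvin and Dyson
\cite{Dyson,Lamb,Fraenkel} assigns to the $i$th ring the axial speed
\begin{equation}\label{eq:speed}
 V_i=\frac{\cP(g_i)}{\kappa_ir_i}
 +\frac{\kappa_i}{4\pi r_i}\Big(\ln 8r_i-\frac12\Big)
 +\frac1{r_i}\sum_{j\ne i}\kappa_j\,\partial_rG\big((r_i,0),(r_j,0)\big).
\end{equation}
For a uniform core of radius $a$, the first two terms give Kelvin's value
$\frac{\kappa_i}{4\pi r_i}(\ln\frac{8r_i}a-\frac14)$. When all the $V_i$ agree,
the model has a stable relative equilibrium, a \emph{bound state} of $N$ rings.
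We ask whether such a state survives for all time under the Euler equation.

Cao and Wang \cite{CW} recently proved all-time persistence for one planar
vortex, and for two of opposite signs, near a strict local minimum of the
Kirchhoff--Routh function. They explain in \cite[Section~8.1]{CW} why the energy
method stops there. If two vortices have the same sign, a filament that leaves
one and reaches the other can gain as much energy as it cost to detach it. They
point out that further progress needs either a new joint estimate or a mechanism
that keeps filaments away from the other cores. In this paper we establish such
a mechanism for vortex rings.

\subsection{Main results}

Fix an integer $N\ge1$ and numbers $M\ge2$ and $0<d<1/100$. The core size
$\e$ is small, and
\[
 \ell:=\ln(1/\e).
\]
The constants $C,c,\e_0>0$ depend only on $N,M,d$, and $\|\cdot\|_1$ is taken
with respect to $\mathrm dx$. A \emph{reference configuration}
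$(r_i,g_i,V)$ consists of radii, profiles and a speed such that:
\begin{enumerate}[label=\textup{(H\arabic*)}]
\item $100d\le r_1$, $\ r_i+100d\le r_{i+1}$, and $r_N\le M$;
\item each $g_i$ is radial and nonincreasing, $0\le g_i\le M\e^{-2}$,
$\supp g_i\subset \overline B_{M\e}(0)$, and $\kappa_i:=\int g_i\in[1/M,M]$;
\item $|V_i-V|\le M\e^{1/2}\ell$ for every $i$, with $V_i$ as in
\eqref{eq:speed}.
\end{enumerate}
By (H2), $\cP(g_i)=\kappa_i^2\ell/(4\pi)+O(1)$. Hence
\begin{equation}\label{eq:Vlead}
 V=\frac{\kappa_i}{4\pi r_i}\,\ell+O(1)\qquad(1\le i\le N).
\end{equation}

\begin{theorem}[Global persistence of $N$ like-signed rings]\label{thm:one}
Let $0<\e<\e_0$, and let $\zeta_{1,0},\dots,\zeta_{N,0}\ge0$ be such that
$(r_i,\zeta_{i,0}^*,V)$ is a reference configuration. Write
$g_i=\zeta_{i,0}^*$. Suppose that
\begin{equation}\label{eq:data}
 \supp\zeta_{i,0}\subset \overline B_{M\e}(r_i,z_i),\qquad
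 |z_i|\le M(\e\ell)^{1/2},\qquad \cD(\zeta_{i,0})\le M\e\ell .
\end{equation}
Then there is $Z\in C^1(\R)$ with
\begin{equation}\label{eq:c1}
 \sup_{t\in\R}|\dot Z(t)-V|\le C\e^{1/2}\ell
\end{equation}
such that, for every $t\in\R$, there are points $b_i(t)\in\Pi$ satisfying
\begin{gather}
 |b_i(t)-(r_i,Z(t))|+\|\zeta_{i,t}-g_i(\cdot-b_i(t))\|_1\le C(\e\ell)^{1/2},
 \label{eq:c2}\\
 \int_\Pi(1+r^2)\min\{1,|x-b_i(t)|\}\,\zeta_{i,t}\dd x\le C\e .\label{eq:c3}
\end{gather}
Moreover, the rings never exchange fluid:
\begin{equation}\label{eq:c4}
 \zeta_{j,t}=0\quad\text{on }B_{4d}(r_i,Z(t))\qquad(j\ne i,\ t\in\R).
\end{equation}
\end{theorem}

\begin{remark}
Reference configurations exist for all distinct radii and all profile shapes.
Take $\kappa_i$ proportional to $r_i$, so that the $V_i$ differ by $O(1)$.
Replacing $g_i$ by $\lambda^{-2}g_i(\cdot/\lambda)$ adds
$-\frac{\kappa_i}{4\pi r_i}\ln\lambda$ to $V_i$ and leaves the other speeds
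unchanged. Bounded dilations therefore make all the speeds equal. The hypotheses
then allow each ring to be displaced in any direction by $O(\e^{1/2})$, which is
much more than its core size. The condition on $\cD$ holds for exactly radial
cores. By \cite[Lemma~3.4]{CW}, it also holds for cores within $O(\e\ell)$ of
these in $L^1$.
\end{remark}

Our second result concerns exact traveling waves. Put
$\|w\|_*=\int(1+r^2)|w|\dd x$.

\begin{theorem}[Stable waves that do not maximize the energy]\label{thm:two}
Let $0<\e<\e_0$ and let $(r_i,g_i,V)$ be a reference configuration. There is a
nonempty set $\cM$ of $N$-tuples $\bar\bz=(\bar\zeta_i)$, invariant under axial
translations, with the following properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Each $\bar\bz\in\cM$ satisfies $\bar\zeta_i^{(r_i)}=g_i$. After an axial
translation it is supported in the balls $\overline B_{d/8}(r_i,0)$ and obeys
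\eqref{eq:c2}--\eqref{eq:c3} with $Z=0$. The function
$\sum_i\bar\zeta_i(r,z-Vt)$ solves \eqref{eq:euler}.
\item The set $\cM$ is orbitally stable. Let $\bar\bz$ be normalized as in
\textup{(i)} and let $\eta>0$. There is $\delta>0$ with the following property.
If $\zeta_{i,0}\ge0$ is supported in $\overline B_{d/2}(r_i,0)$, its profile at
radius $r_i$ satisfies \textup{(H2)} with $2M$ in place of $M$, and
$\sum_i\|\zeta_{i,0}-\bar\zeta_i\|_1<\delta$, then
\[
 \sup_{t\in\R}\ \inf_{\bz'\in\cM}\ \sum_i\|\zeta_{i,t}-\zeta_i'\|_*\le\eta .
\]
\item Let $N\ge2$ and $\bar\omega=\sum_i\bar\zeta_i$. Every $L^1$ neighborhood
of $\bar\omega$ contains a function $\omega$ such that $\omega/r$ is a
rearrangement of $\bar\omega/r$ with respect to $r\dd x$,
$P(\omega)=P(\bar\omega)$, and $E(\omega)>E(\bar\omega)$.
\end{enumerate}
\end{theorem}

Part (iii) shows that the same-sign obstruction is really present. These waves
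are stable even though they violate the variational stability criterion of
Kelvin, Arnold and Benjamin \cite{Benjamin}.

Two limitations should be stated at once. We do not settle the same-sign
problem in the bounded planar domains of \cite{CW}. Also, our smallness
threshold is $O(\e\ell)$, whereas that of \cite{CW} does not depend on $\e$.
Both points are discussed in Section~\ref{sec:discussion}.

\subsection{Relation to earlier work}

To our knowledge, Theorems~\ref{thm:one} and \ref{thm:two} are the first
all-time stability results for two or more thin rings of the same sign. We
compare them with three lines of work.

\begin{enumerate}[label=\textup{(\roman*)}]
\item \emph{One ring.} Concentration for all time goes back to Benedetto,
Caglioti and Marchioro \cite{BCM}. Guo, Jeong and Zhao \cite{GJZ} track a single
ring of arbitrary core shape for all time, with an $O(1)$ error in the speed.
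They also show that peripheral vorticity is left behind in a wake. Orbital
stability of single steady rings is proved in \cite{Choi,CLQZZ}. In all these
results the conservation laws are coercive.

\item \emph{Several rings.} For general data, the known results describe the
motion on times of order $1/\ell$, during which a ring moves a bounded distance;
see \cite{BuCaMa} and the survey in \cite{GJZ}. The gluing construction of
leapfrogging rings \cite{DDMW} has the same time scale. Special solutions are
known for all time, among them traveling clusters \cite{ALW} and time-periodic
leapfrogging pairs \cite{GHH}. These constructions do not give stability.

\item \emph{Several planar vortices.} The all-time theorems of \cite{CJY,CW}
rely on the favorable sign of the interaction between opposite vortices. Those
of Zbarsky \cite{Zbarsky} and Abe, Jeong and Yao \cite{AJY} concern structures
that move apart, so that their interaction decays. For like-signed vortices at
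bounded distance, Meyer \cite{Meyer} obtains algebraically long times. Our rings
stay at bounded distance forever, and their interaction has the unfavorable
sign.
\end{enumerate}

Several tools come from these papers. The layer-cake treatment of the deficit is
that of \cite{Meyer,CW}. The joint use of circulation and impulse to control
tails appears in \cite{GJZ}, as does the use of an $r^2$-weighted moment to
locate a ring. The front barrier combines the confinement method of \cite{ISG}
with the monotonicity idea of soliton theory \cite{MMT}. Lagrangian control of
the fluid exchanged between separating dipoles is used in \cite{AJY}. The
compactness argument for Theorem~\ref{thm:two} follows Burton \cite{Burton05}.
The main new ingredient is Proposition~\ref{prop:barrier}.

\subsection{Organization of the paper}

Section~\ref{sec:setting} states the quantitative theorem and outlines its
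proof. Section~\ref{sec:kernel} collects kernel bounds, Section~\ref{sec:energy}
proves the fixed-time energy estimates, and Section~\ref{sec:barrier} constructs
the barriers. Theorem~\ref{thm:one} is proved in Section~\ref{sec:global} and
Theorem~\ref{thm:two} in Section~\ref{sec:waves}.

\section{Quantitative estimates and proof strategy}\label{sec:setting}

\subsection{Several functionals}

Fix a reference configuration. The conserved quantity that we use is
\[
 \cL(\omega)=E(\omega)-\frac V2P(\omega).
\]
Its finite-dimensional counterpart is
\[
 \cF(\mathbf R,\mathbf z)=\sum_i\Big[e_i(R_i)-\frac V2\kappa_iR_i^2\Big]
 +\sum_{i<j}\kappa_i\kappa_jG\big((R_i,z_i),(R_j,z_j)\big),
\]
where
\[
 e_i(R)=R\Big[\cP(g_i)+\frac{\kappa_i^2}{4\pi}
 \Big(\ln8R+\frac12\ln\frac R{r_i}-2\Big)\Big].
\]
Let $\mathbf r=(r_1,\dots,r_N)$ and $\cF_0=\cF(\mathbf r,0)$. By
\eqref{eq:speed},
\begin{equation}\label{eq:gradF}
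 \partial_{R_i}\cF(\mathbf r,0)=\kappa_ir_i(V_i-V).
\end{equation}

For $\zeta\ge0$ with circulation $\kappa$, define its \emph{radius}
$R=(P(\zeta)/\kappa)^{1/2}$, its \emph{deficit}
\[
 \Delta(\zeta)=R\Big[\cP(\zeta^{(R)})+\frac{\kappa^2}{4\pi}(\ln8R-2)\Big]-E(\zeta),
\]
and its \emph{spread} about a point $b$,
\[
 Y(\zeta,b)=\int(1+r^2)\min\{1,|x-b|\}\,\zeta\dd x .
\]
A \emph{state} is a tuple $\bz=(\zeta_i)$ of nonnegative functions with compact
support in $\Pi$ such that $\zeta_i^{(r_i)}=g_i$. We write $\omega=\sum_i\zeta_i$
and $R_i$ for the radius of $\zeta_i$. The flow maps states to states. Every
state satisfies $\omega\le Cr\e^{-2}$ and, by \eqref{eq:dilate},
\begin{equation}\label{eq:Ei}
 E(\zeta_i)=e_i(R_i)-\Delta(\zeta_i).
\end{equation}
Set
\[
 m:=\e\ell^{1/4}.
\]
A state is \emph{separated around the height $Z$} if, for all $i$,
\begin{gather}
 \int_{\Pi\setminus B_d(r_i,Z)}(1+r^2)\zeta_i\dd x\le m,\tag{S1}\label{S1}\\
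 \zeta_j=0\quad\text{on }B_{4d}(r_i,Z)\qquad(j\ne i).\tag{S2}\label{S2}
\end{gather}
Once $Z$ is given, we split the vorticity into cores and tail:
\[
 \zeta_i^c=\zeta_i\mathbf 1_{B_d(r_i,Z)},\qquad \zeta_i^o=\zeta_i-\zeta_i^c,
 \qquad \omega^c=\sum_i\zeta_i^c,\qquad\omega^o=\sum_i\zeta_i^o .
\]

\subsection{Quantitative estimates}

\begin{theorem}\label{thm:main}
Let $0<\e<\e_0$, and let $\bz_0$ be a state such that
\begin{equation}\label{eq:small}
 \supp\zeta_{i,0}\subset\overline B_{d/2}(r_i,0),\qquad
 \cL(\omega_0)\ge\cF_0-M\e\ell .
\end{equation}
Then there is $Z\in C^1(\R)$ such that $\bz_t$ is separated around $Z(t)$ for
every $t\in\R$, and \eqref{eq:c1}--\eqref{eq:c4} hold.
\end{theorem}

\subsection{Proof strategy}

\begin{enumerate}[label=\textup{Step~\arabic*.}]
\item \emph{Conditional energy estimate.} If no foreign vorticity is near a
core, the interaction of two rings is bounded above by its value for circular
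filaments, up to errors that the deficits absorb. The conservation of $\cL$ then
gives $\|\omega^o\|_*\le C\e$ and controls the shapes and positions.

\item \emph{Front barrier.} The rings move at speed $V\asymp\ell$, and the fluid
away from the cores is left behind. We show that no vorticity ever gets more
than $4d$ ahead of them.

\item \emph{No exchange.} A tail of circulation $\e$ can induce velocities of
size $\e^{-1/2}\gg V$, so individual particles need not be left behind. We
surround each core from behind by a family of cup-shaped curves. During a time
of order $1/V$, at least half of these curves meet very little tail vorticity. A
particle cannot cross all of them before the cup has moved on.

\item \emph{Global propagation.} Steps 2 and 3 derive \eqref{S2} from
\eqref{S1} and a bound on the speed. Step~1 then improves both of these, and a
first-exit argument closes the loop.
\end{enumerate}

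\section{Kernel estimates}\label{sec:kernel}

We use the following classical properties of $F$; see \cite[Section~2]{FS}.
We have $F>0$ and $F'<0$, and
\begin{equation}\label{eq:F}
 \begin{aligned}
 &F(q)=\ln\frac8{\sqrt q}-2+O(\sqrt q),\qquad qF'(q)=-\frac12+O(\sqrt q)
 &&(q\le1),\\
 &F(q)+q|F'(q)|\le Cq^{-3/2}&&(q\ge1).
 \end{aligned}
\end{equation}
Let $K(x,x')=r^{-1}(-\partial_zG,\partial_rG)$ be the velocity kernel, and set
\[
 S(x,x')=|K(x,x')+K(x',x)|.
\]
We also use the \emph{volume coordinates} $y=y(x)=(r^2/2,z)$, for which
$\mathrm dy=r\dd x$.

\begin{lemma}\label{lem:kernel}
For all $x\ne x'$ in $\Pi$,
\begin{gather}
 |K(x,x')|\le\frac C{|x-x'|},\qquad S(x,x')\le\frac C{(r'|x-x'|)^{1/2}},
 \label{eq:K}\\
 2\pi G(x,x')\le\frac{r+r'}2\ln_+\frac1{|y-y'|}+C(1+r^2+r'^2).\label{eq:Gglobal}
\end{gather}
If $d\le r'\le2M$, then for all $x\in\Pi$,
\begin{equation}\label{eq:local}
 G(x,x')+S(x,x')\le C\Big(1+\ln_+\frac1{|x-x'|}\Big).
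\end{equation}
\end{lemma}

\begin{proof}
With $q=|x-x'|^2/(rr')$, differentiation gives
\[
 K=\frac{F'(q)}{\pi r\sqrt{rr'}}\,(z'-z,\ r-r')
 +\frac1{4\pi r}\sqrt{\frac{r'}r}\,\big(F(q)-2qF'(q)\big)\,(0,1).
\]
If $q\le1$, then $r\asymp r'$ and $|K|\le C/|x-x'|$. In $K(x,x')+K(x',x)$ the
first term is multiplied by $1-r/r'$, so $S\le C\ln(2/q)/r'$. If $q\ge1$, then
$r,r'\le2|x-x'|$. In that case the two terms of $K$ are bounded by
$Crr'^2|x-x'|^{-4}$ and $Cr'^2|x-x'|^{-3}$, and $G\le Crr'/|x-x'|$. These bounds
give \eqref{eq:K} and \eqref{eq:local}. For \eqref{eq:Gglobal}, use
$F(q)\le C+\frac12\ln_+(1/q)$ and $|y-y'|\le(1+r+r')|x-x'|$.
\end{proof}

\begin{lemma}\label{lem:pot}
Let $0\le w,w'\le Cr\e^{-2}$ and $\mu=\int w$. For all $x\in\Pi$,
\begin{align}
 \int S(x,x')w(x')\dd x'&\le C(\mu/\e)^{2/3},\label{eq:p1}\\
 \int\frac{w(x')}{|x-x'|}\dd x'&\le\mu+C\e^{-6/5}\mu^{1/10}\|w\|_*^{3/10}.
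 \label{eq:p2}
\end{align}
If $r\le3M$, then
\begin{equation}\label{eq:p3}
 \int\ln_+\frac1{|x-x'|}\,w(x')\dd x'\le C(\mu\ell+\e^2),\qquad
 \int_{|x-x'|<1}\frac{w(x')}{|x-x'|}\dd x'\le\frac{C\mu^{1/2}}\e .
\end{equation}
Finally,
\begin{equation}\label{eq:p4}
 \iint Gww'\le C\ell\|w\|_*\|w'\|_*+C\e^2(\|w\|_*+\|w'\|_*).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:K}, on the set $\{S(x,\cdot)>\lambda\}$ we have $|x-x'|<C/\lambda$
and $r'<C\lambda^{-2}|x-x'|^{-1}$. Its $r'\dd x'$-measure is thus at most
$C\lambda^{-3}$. Hence $\int Sw\le\lambda\mu+C\e^{-2}\lambda^{-2}$, and
\eqref{eq:p1} follows by optimizing $\lambda$.

For \eqref{eq:p2}, write $w\le C\e^{-6/5}(r^{3/2}w)^{2/5}$. Apply H\"older's
inequality on $B_1(x)$ with exponents $5/2$ and $5/3$, and use
$\int r^{3/2}w\le\mu^{1/4}\|w\|_*^{3/4}$.

In \eqref{eq:p3} we have $w\le C\e^{-2}$ on $B_1(x)$. Split the two integrals at
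distances $\e^2$ and $\e\mu^{1/2}$, respectively. The first of these splittings
is valid everywhere in volume coordinates, since $w/r\le C\e^{-2}$. Combined
with \eqref{eq:Gglobal}, it gives \eqref{eq:p4}.
\end{proof}

We also record an elementary fact. Let $g$ be radial and nonincreasing, with
$0\le g\le C\e^{-2}$ and support in $B_{C\e}(0)$. If $|T(x)-x|\le\beta\le C\e$
wherever $g(x)+g(T(x))>0$, then
\begin{equation}\label{eq:BV}
 \|g\circ T-g\|_1\le C\beta/\e .
\end{equation}
Indeed, corresponding superlevel sets differ only inside an annulus of area at
most $C\e\beta$.

\section{Energy estimates at a fixed time}\label{sec:energy}

\subsection{One ring}

We use the inequality of Yan and Yao \cite[Theorem~1.1]{YY}, in the form given
in \cite[Lemma~3.1]{CW}. If $f\ge0$ is bounded, compactly supported and
nonzero, and $\supp f^*\subset B_\rho(0)$, then
\begin{equation}\label{eq:YY}
 \cD(f)\ge c\,\rho^{-2}\|f\|_1\|f\|_\infty^{-1}\inf_b\|f-f^*(\cdot-b)\|_1^2 .
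\end{equation}

\begin{proposition}\label{prop:onering}
Let $\zeta$ be a component of a state, and suppose that its radius satisfies
$d\le R\le2M$. There is a point $a=(R,z_0)$ such that
\begin{equation}\label{eq:coerc}
 c\,\ell\,Y(\zeta,a)\le\Delta(\zeta)+C\e\ell .
\end{equation}
If $\Delta(\zeta)\le L\e\ell$, there is a point $b$ such that
\begin{equation}\label{eq:shape}
 |b-a|\le C_L\e,\qquad\|\zeta-\zeta^{(R)}(\cdot-b)\|_1\le C_L(\e\ell)^{1/2}.
\end{equation}
\end{proposition}

\begin{proof}
Replacing $\zeta$ by $\kappa^{-1}R^2\zeta(R\,\cdot)$ divides $\Delta$ by
$\kappa^2R$. We may therefore assume $\kappa=R=1$. Define $f(y(x))=\zeta(x)/r$,
and extend $f$ by zero. Then $f\dd y=\zeta\dd x$ and $f^*=\zeta^{(1)}$, and
\[
 \int f\dd y=\int\frac{1+r^2}2f\dd y=1 .
\]
Fix $h_0=C\e$ larger than the diameter of $\supp f^*$. For $h>0$ set
\[
 J_h(f)=\iint_{|y-y'|<h}f(y)f(y'),\qquad
 \tau(h)=\iint_{|y-y'|\ge h}\frac{1+r^2}2f(y)f(y').
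\]

\smallskip\noindent\textbf{Step 1: a layer-cake inequality.}
Let $a=(1,z_0)$ be arbitrary, and put $w(x)=(1+r^2)\min\{1,|x-a|\}$ and
$Y=Y(\zeta,a)$. We claim that
\[
 2\pi G(x,x')\le\frac{r+r'}2\ln_+\frac1{|y-y'|}+\ln8-2+C\big(w(x)+w(x')\big).
\]
If both points lie in $B_{1/4}(a)$, this follows from \eqref{eq:F}, because
$|y-y'|<1$ and $|y-y'|/|x-x'|=1+O(w(x)+w(x'))$. Otherwise
$w(x)+w(x')\ge c(1+r^2+r'^2)$, and \eqref{eq:Gglobal} applies.

We integrate this bound, using symmetry and $r\le(1+r^2)/2$. This gives
\[
 4\pi E(\zeta)\le\int_0^1(1-\tau(h))\frac{\mathrm dh}h+\ln8-2+CY .
\]
Since $|r^2-1|\le Cw$ and $f\le C\e^{-2}$, we have
$1-\tau(h)\le J_h(f)+CYh^2\e^{-2}$. We use this for $h\le h_0$. On the other
hand, $4\pi\cP(f^*)=\int_0^1J_h(f^*)\dd h/h$, and $J_h(f^*)=1$ for $h\ge h_0$.
Therefore
\begin{equation}\label{eq:cake}
 4\pi\Delta+CY\ge\int_0^{h_0}\big(J_h(f^*)-J_h(f)\big)\frac{\mathrm dh}h
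 +\int_{h_0}^1\tau(h)\frac{\mathrm dh}h .
\end{equation}
The first integrand is nonnegative by the Riesz rearrangement inequality.

\smallskip\noindent\textbf{Step 2: choice of the center.}
Let
\[
 \widetilde Y=\int_0^1\tau(h)\dd h
 =\iint\min\{1,|y-y'|\}\frac{1+r^2}2f(y)f(y').
\]
There is a point $p$ with $p_1\ge0$ and
$\int\min\{1,|y-p|\}(\frac12+y_1)f\le\widetilde Y$. Since $\int y_1f=\frac12$,
\[
 |p_1-\tfrac12|\le\int(1+y_1+p_1)\min\{1,|y-p|\}f\le C(1+p_1)\widetilde Y .
\]
Choose $a=(1,p_2)$. If $\widetilde Y$ is small, then
$|y(a)-p|\le C\widetilde Y$. As $|x-a|\le2|y-y(a)|$, we get
$Y\le C\widetilde Y$. If $\widetilde Y$ is not small, the same bound follows
from $Y\le2$.

Both $\tau(h)$ and $1/h$ are nonincreasing. Chebyshev's integral inequality
therefore gives
\[
 \int_{h_0}^1\tau(h)\frac{\mathrm dh}h\ge\ln\frac1{h_0}\int_{h_0}^1\tau(h)\dd h
 \ge(\widetilde Y-h_0)\ln\frac1{h_0}.
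\]
Insert this in \eqref{eq:cake}. For small $\e$ the term $CY$ is absorbed, and
\eqref{eq:coerc} follows.

\smallskip\noindent\textbf{Step 3: the shape.}
Now let $\Delta\le L\e\ell$, and allow $C$ to depend on $L$. Then $Y\le C\e$.
Since $1-J_h(f)\le2\tau(h)$, \eqref{eq:cake} yields
\[
 \int_0^1\big(J_h(f^*)-J_h(f)\big)\frac{\mathrm dh}h\le C\e\ell .
\]
Let $f_1=f\mathbf 1_{B_{1/2}(y(a))}$. Then $\|f-f_1\|_1\le C\e$, so that
\[
 J_h(f)-J_h(f_1)\le C\e\min\{1,h^2/\e^2\},\qquad J_h(f_1^*)\le J_h(f^*).
\]
The supports of $f_1$ and $f_1^*$ have diameter at most one. Hence
\[
 4\pi\cD(f_1)=\int_0^1\big(J_h(f_1^*)-J_h(f_1)\big)\frac{\mathrm dh}h\le C\e\ell .
\]
By \eqref{eq:YY} and $\|f^*-f_1^*\|_1\le C\e$, there is $y_0$ with
$\|f-f^*(\cdot-y_0)\|_1\le C(\e\ell)^{1/2}$. In particular, $B_{h_0}(y_0)$
carries at least half of the mass of $f$. Thus $Y\le C\e$ forces
$|y_0-y(a)|\le C\e$.

Define $b$ by $y(b)=y_0$. On $B_{C\e}(b)$ we have $r=1+O(\e)$ and
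$y(x)-y_0=x-b+O(\e^2)$. Returning to the variable $x$ with the help of
\eqref{eq:BV}, we obtain \eqref{eq:shape}.
\end{proof}

\subsection{Conditional estimate for \texorpdfstring{$N$}{N} rings}

\begin{proposition}\label{prop:inside}
Let $\bz$ be a state that is separated around $Z$ and satisfies
$\cL(\omega)\ge\cF_0-M\e\ell$. Then there are points $b_i$ such that, with $z_*$
denoting the height of $b_1$,
\begin{gather}
 |R_i-r_i|\le C\e^{1/2},\qquad|\Delta(\zeta_i)|\le C\e\ell,\qquad
 Y(\zeta_i,b_i)\le C\e,\label{eq:in1}\\
 |b_i-(r_i,z_*)|+\|\zeta_i-g_i(\cdot-b_i)\|_1\le C(\e\ell)^{1/2}.\label{eq:in2}
\end{gather}
Moreover, $b_1$ is within $C\e$ of $B_d(r_1,Z)$.
\end{proposition}

\begin{proof}
By \eqref{S1}, $|R_i-r_i|\le2d$. Let $a_i=(R_i,z_i)$ be given by
Proposition~\ref{prop:onering}, and write $Y_i=Y(\zeta_i,a_i)$ and
$\Delta_i=\Delta(\zeta_i)$.

Let $i\ne j$. The kernel $G$ is bounded and Lipschitz on the set
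$\{|r-r_i|\le2d,\ |r'-r_j|\le2d\}$. Hence
\[
 \iint G\zeta_i^c\zeta_j^c\le\kappa_i\kappa_jG(a_i,a_j)+C(Y_i+Y_j).
\]
By \eqref{S2}, the supports of $\zeta_i^c$ and $\zeta_j^o$ are at least $3d$
apart. So \eqref{eq:local} gives $\iint G\zeta_i^c\zeta_j^o\le Cm$. By
\eqref{eq:p4}, also $\iint G\zeta_i^o\zeta_j^o\le Cm$. Altogether,
\begin{equation}\label{eq:cross}
 \iint G\zeta_i\zeta_j\le\kappa_i\kappa_jG(a_i,a_j)+C(Y_i+Y_j)+Cm .
\end{equation}
This plays the role of the missing estimate (8.2) of \cite{CW}. Without
\eqref{S2}, the terms $Y_i+Y_j$ would carry a factor $\ell$ and could not be
absorbed below.

We next bound $\cF$. Since $F'<0$,
\[
 G(a_i,a_j)\le G\big((R_i,0),(R_j,0)\big)-c\min\{1,|z_i-z_j|^2\}.
\]
On the box $|R_i-r_i|\le2d$, the Hessian of $\cF(\cdot,0)$ equals
$-V\operatorname{diag}(\kappa_i)+O(1)$, which is at most $-c\ell$. By
\eqref{eq:gradF} and (H3), the gradient at $\mathbf r$ is $O(\e^{1/2}\ell)$.
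Young's inequality then gives
\[
 \cF(\mathbf R,\mathbf z)\le\cF_0+C\e\ell-c\ell|\mathbf R-\mathbf r|^2
 -c\sum_{i<j}\min\{1,|z_i-z_j|^2\}.
\]
We combine this with \eqref{eq:Ei}, \eqref{eq:cross} and the lower bound on
$\cL$:
\[
 \sum_i\Delta_i+c\ell|\mathbf R-\mathbf r|^2+c\sum_{i<j}\min\{1,|z_i-z_j|^2\}
 \le C\sum_iY_i+C\e\ell .
\]
By \eqref{eq:coerc}, $CY_i\le\frac12(\Delta_i+C\e\ell)$ for small $\e$, and
$\Delta_i\ge-C\e\ell$. It follows that
\[
 |\Delta_i|\le C\e\ell,\quad Y_i\le C\e,\quad|R_i-r_i|\le C\e^{1/2},\quad
 |z_i-z_j|\le C(\e\ell)^{1/2}.
\]
Take $b_i$ from \eqref{eq:shape}. By \eqref{eq:dilate} and \eqref{eq:BV},
$\|\zeta_i^{(R_i)}-g_i\|_1\le C\e^{1/2}$. This proves \eqref{eq:in1} and
\eqref{eq:in2}. The last assertion follows from $Y(\zeta_1,b_1)\le C\e$ and
\eqref{S1}.
\end{proof}

\section{Two moving barriers}\label{sec:barrier}

Throughout this section, $\bz_t$ is the solution with initial data as in
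Theorem~\ref{thm:main}, and $Z\in C^1([0,T])$ satisfies
\begin{equation}\label{eq:boot}
 |Z(0)|\le d,\qquad \frac V2\le\dot Z(t)\le2V,\qquad
 \text{\eqref{S1} holds for $\bz_t$ and $Z(t)$}\qquad(0\le t\le T).
\end{equation}
Our aim is to deduce \eqref{S2}. No constant depends on $T$. We repeatedly use
the identity
\[
 \frac{\mathrm d}{\mathrm dt}\int\phi\,\omega_t
 =\int(\partial_t\phi+u\cdot\nabla\phi)\,\omega_t\qquad(\phi\in C^1).
\]

\subsection{The front barrier}

\begin{proposition}\label{prop:front}
Under \eqref{eq:boot}, $\supp\omega_t\subset\{z\le Z(t)+4d\}$ for $0\le t\le T$.
\end{proposition}

\begin{proof}
Let $k=13\ell/d$, and set
\[
 \phi=e^{k(z-Z(t)-2d)},\qquad I(t)=\int\phi\,\omega_t .
\]
Then $I(0)\le C$. If $z\ge z'$, then $\phi(x')\le\phi(x)$ and
$\phi(x)-\phi(x')\le\phi(x)\min\{1,k|x-x'|\}$. By \eqref{eq:K},
\[
 |\phi(x)K(x,x')+\phi(x')K(x',x)|
 \le C\phi(x)\big[\min\{k,|x-x'|^{-1}\}+S(x,x')\big].
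\]
Symmetrizing the transport term, we obtain
\[
 \dot I\le-k\dot ZI+Ck\int\phi U\omega_t,\qquad
 U(x):=\int\big[\min\{k,|x-x'|^{-1}\}+S(x,x')\big]\omega_t(x')\dd x'.
\]
By \eqref{eq:p1}, $U\le C\e^{-2/3}$ everywhere. We use this where
$z\le Z+2d$, since $\phi\le1$ there. If $z\ge Z+2d$, the cores are at distance
at least $d$, and \eqref{eq:p1} applied to $\omega^o$ gives
\[
 U\le C+Ckm+C(m/\e)^{2/3}\le C\ell^{1/6}.
\]
Since $\dot Z\ge c\ell$, we find $\dot I\le k(-I+C\e^{-2/3})$. Thus
$I\le C\e^{-2/3}$ on $[0,T]$, and
\[
 \int_{\{z\ge Z+3d\}}\omega_t\le C\e^{-2/3}e^{-kd}\le\e^{12}.
\]
Now take a point with $z\ge Z+4d$. By \eqref{eq:K}, the vorticity below the
height $Z+3d$ induces a bounded velocity there. The remaining vorticity does so
as well, by \eqref{eq:p2} and conservation of impulse. Hence $|u|\le C<\dot Z$
on $\{z\ge Z+4d\}$, and no trajectory can enter this region.
\end{proof}

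\subsection{No exchange between the rings}

\begin{proposition}\label{prop:barrier}
Under \eqref{eq:boot}, condition \eqref{S2} holds for $\bz_t$ and $Z(t)$ for all
$0\le t\le T$.
\end{proposition}

\begin{proof}
Fix $i$, and call a trajectory \emph{foreign} if it starts in $\supp\zeta_{j,0}$
for some $j\ne i$. Let $\gamma:\R\to[-10d,20d]$ be smooth, with
\[
 \gamma(\rho)=-10d\quad(|\rho|\le4d),\qquad\gamma(\rho)=20d\quad(|\rho|\ge10d).
\]
Let $\Theta=4d/V\asymp1/\ell$, $t_n=n\Theta$, and
\[
 s_n(x)=z-Z(t_n)-\gamma(r-r_i).
\]
The level curves of $s_n$ near level zero are cups that hold the $i$th core and
open in the direction of motion. We prove the following claim.

\smallskip
\emph{A foreign trajectory with $s_n\le0$ at time $t_n$ satisfies $s_n\le2d$ on
$[t_n,t_{n+1}]\cap[0,T]$.}
\smallskip

The proposition follows from the claim by induction. Indeed, $s_0\le0$ on the
foreign supports at time zero, and $s_{n+1}\le s_n-2d$ because $\dot Z\ge V/2$.
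Moreover, $s_n\ge6d$ on $B_{4d}(r_i,Z(t))$ for $t\ge t_n$.

To prove the claim, translate so that $t_n=0$ and $Z(t_n)=0$, and write
$s=s_n$. During the step, $0\le Z(t)\le8d$.

\smallskip\noindent\textbf{Step 1: remove the velocity of the cores.}
Let
\[
 \Sigma=\{-d\le s\le3d\},\qquad Q=\Sigma\cap\{|r-r_i|\le10d\}.
\]
On $\Sigma\setminus Q$ we have $z\ge19d$. By Proposition~\ref{prop:front},
\begin{equation}\label{eq:Q}
 \Sigma\cap\supp\omega_t\subset Q .
\end{equation}
The compact set $Q$ stays at distance at least $3d$ from all the balls
$B_d(r_j,Z(t))$. This is clear if $j\ne i$ or if $|r-r_i|\ge4d$. If
$|r-r_i|\le4d$, it holds because then $z\le-7d$.

Let $u^c$ and $u^o$ be the velocities induced by $\omega^c$ and $\omega^o$. Let
$v$ be $u^c$ multiplied by a smooth cutoff that equals one on $Q$ and is
supported within distance $d$ of $Q$. Then $v$ is continuous in time and
$\|v\|_{C^3}\le C$. Solve
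\[
 \partial_t\sigma+v\cdot\nabla\sigma=0,\qquad\sigma(\cdot,0)=s .
\]
On the time interval under consideration,
\begin{equation}\label{eq:sigma}
 |\sigma-s|\le C/\ell,\qquad|\nabla\sigma|+|\nabla^2\sigma|\le C .
\end{equation}

\smallskip\noindent\textbf{Step 2: many level curves stay nearly free of
vorticity.}
Let $h=C_2m$, where $C_2\ge1$ will be fixed below. Until then, the constants do
not depend on $C_2$. Let $0\le\chi\le1$ be a smooth cutoff, equal to one on
$[-d/2,d/2]$ and supported in $[-d,d]$. For $a\in[d/2,d]$, define
\[
 D=\sqrt{(\sigma-a)^2+h^2},\qquad\phi=\frac{\chi(\sigma-a)}D,\qquad
 \cN_a(t)=m\ell+\int\phi\,\omega_t .
\]
By \eqref{eq:sigma}, $\supp\phi\subset\Sigma$. So only $\omega^o$ contributes to
$\cN_a$. Since $1/D\le\phi+2/d$,
\begin{equation}\label{eq:Dint}
 \int D^{-1}\omega^o\le C\cN_a .
\end{equation}
Fubini's theorem gives $\int_{d/2}^d\cN_a(0)\dd a\le Cm\ell$. Hence, for a
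suitable $C_1$, the set
\[
 \mathcal G=\{a\in[d/2,d]:\cN_a(0)\le C_1m\ell\}
\]
has measure at least $d/4$.

We have $|\nabla\phi|\le CD^{-2}$ and $|\nabla^2\phi|\le CD^{-3}$. We claim that
\begin{equation}\label{eq:diff}
 |\nabla\phi(x)-\nabla\phi(x')|\le\frac{C|x-x'|}{h\,D(x)D(x')} .
\end{equation}
Assume $D(x)\le D(x')$, and recall that $D\ge h$ and $|\nabla D|\le C$. If
$|x-x'|\le cD(x')$ with $c$ small, then $D\asymp D(x')$ on the segment
$[x,x']$, and the bound on $\nabla^2\phi$ applies. Otherwise the left side is at
most $CD(x)^{-2}$, while $1\le C|x-x'|/D(x')$. This proves \eqref{eq:diff}.

By \eqref{eq:Q} and the equation for $\sigma$, we have
$\dot\cN_a=\int u^o\cdot\nabla\phi\;\omega^o$. Symmetrization turns this into
\[
 \dot\cN_a=\frac12\iint\Big[\big(\nabla\phi(x)-\nabla\phi(x')\big)\cdot K(x,x')
 +\nabla\phi(x')\cdot\big(K(x,x')+K(x',x)\big)\Big]\omega^o(x)\omega^o(x').
\]
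By \eqref{eq:K}, \eqref{eq:diff} and \eqref{eq:Dint}, the first term is at most
$C\cN_a^2/h$. In the second term $x'\in Q$. Thus \eqref{eq:local} and
\eqref{eq:p3} give $\int S(x,x')\omega^o(x)\dd x\le Cm\ell$. As
$|\nabla\phi|\le C/(hD)$, this term is also at most $C\cN_a^2/h$. Therefore
\[
 \frac1{\cN_a(t)}\ge\frac1{\cN_a(0)}-\frac{C\Theta}h
 \ge\frac1{\cN_a(0)}-\frac C{C_2m\ell}.
\]
We fix $C_2$ so large that
\begin{equation}\label{eq:good}
 \cN_a(t)\le2C_1m\ell\qquad\text{for all }a\in\mathcal G
 \text{ throughout the step.}
\end{equation}

\smallskip\noindent\textbf{Step 3: the tail velocity is small on these curves.}
Let $x\in Q$ and $\sigma(x,t)=a\in\mathcal G$. By \eqref{eq:sigma},
$D(x')\le C(|x-x'|+h)$. By \eqref{eq:K}, \eqref{eq:Dint} and \eqref{eq:good},
the part of $\omega^o$ outside $B_h(x)$ contributes at most $Cm\ell$ to
$|u^o(x)|$. The part inside $B_h(x)$ has circulation at most
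$Ch\cN_a\le Cm^2\ell$. Using \eqref{eq:p3} for that part, we conclude that
\begin{equation}\label{eq:slow}
 |u^o(x,t)|\le Cm\ell+C\,\frac{m\ell^{1/2}}\e\le C\ell^{3/4}.
\end{equation}

\smallskip\noindent\textbf{Step 4: there is not enough time to cross.}
Let $X(t)$ be a foreign trajectory with $s(X(0))\le0$, and put
$p(t)=\sigma(X(t),t)$. This is a $C^1$ function with $p(0)\le0$. Whenever
$p(t)\in\mathcal G$, we have $X(t)\in Q$ by \eqref{eq:Q}. At such times
\eqref{eq:slow} gives
\[
 |\dot p|=|u^o\cdot\nabla\sigma|\le C\ell^{3/4}.
\]
If $p$ reached the value $d$ at some time $t$ of the step, it would take every
value in $\mathcal G$. The area formula would then give
\[
 \frac d4\le|\mathcal G|\le\int_0^t\mathbf 1_{\mathcal G}(p)\,|\dot p|\dd t'
 \le C\ell^{3/4}\Theta\le C\ell^{-1/4},
\]
which is false for small $\e$. Hence $p<d$, and $s(X(t))\le2d$ by
\eqref{eq:sigma}. This proves the claim.
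\end{proof}

\section{Global persistence}\label{sec:global}

\subsection{The speed of the frame}

Let $\rho$ be a smooth radial cutoff, equal to one on $B_{2d}(0)$ and supported
in $B_{3d}(0)$. Define
\[
 \theta_Z(x)=r^2(z-Z)\,\rho\big(x-(r_1,Z)\big),\qquad
 W(\omega,Z)=\frac{\int u\cdot\nabla\theta_Z\;\omega}{\int\partial_z\theta_Z\;\omega}.
\]
Under \eqref{S1}, the denominator is bounded below by a positive constant.

\begin{lemma}\label{lem:speed}
In the situation of Proposition~\ref{prop:inside}, suppose also that
$|\int\theta_Z\omega|\le L\e$. Then, for $\e$ small depending on $L$,
\[
 |z_*-Z|\le C_L\e,\qquad\|\omega^o\|_*\le C\e,\qquad
 |W(\omega,Z)-V|\le C\e^{1/2}\ell .
\]
\end{lemma}

\begin{proof}
By \eqref{S2} and \eqref{eq:in1},
$\int\theta_Z\omega=\kappa_1\theta_Z(b_1)+O(\e)$. Since
$b_1\in B_{2d}(r_1,Z)$, this gives $|z_*-Z|\le C_L\e$. Each $b_i$ is then within
$C(\e\ell)^{1/2}$ of $(r_i,Z)$, and \eqref{eq:in1} gives
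$\|\omega^o\|_*\le C\e$. In particular, the denominator of $W$ is
$\kappa_1R_1^2+O(\e)$.

The numerator is $\iint H\omega\omega$, where
\[
 2H(x,x')=\nabla\theta_Z(x)\cdot K(x,x')+\nabla\theta_Z(x')\cdot K(x',x).
\]
By Lemma~\ref{lem:kernel}, $|H|\le C(1+\ln_+\frac1{|x-x'|})$. Also $H=0$ unless
one of the two points lies in $B_{3d}(r_1,Z)$. By \eqref{eq:p3}, the terms
containing $\omega^o$ are therefore $O(\e\ell)$.

On the first core, $\nabla\theta_Z\cdot K=r\partial_rG-2(z-Z)\partial_zG$. Hence
the interaction of this core with the $j$th core contributes
\[
 \kappa_1\kappa_j\,r_1\partial_rG\big((r_1,0),(r_j,0)\big)+O\big((\e\ell)^{1/2}\big).
\]
For two points of the first core, we use that $G$ is homogeneous of degree one.
This gives Lamb's identity \cite{Lamb} and, by \eqref{eq:F}, its expansion:
\[
 H=\frac12G-\frac32(z-z')\partial_zG
 =\frac12G+\frac{3\sqrt{rr'}}{4\pi}\frac{(z-z')^2}{|x-x'|^2}+O(|x-x'|).
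\]
By \eqref{eq:p4}, \eqref{eq:Ei} and \eqref{eq:in1},
$E(\zeta_1^c)=e_1(R_1)+O(\e\ell)$. The bounded kernel $(z-z')^2/|x-x'|^2$ has
integral $\kappa_1^2/2$ against $g_1(x)g_1(x')$, because $g_1$ is radial. By
\eqref{eq:in2}, we obtain
\[
 \iint H\zeta_1^c\zeta_1^c
 =e_1(R_1)+\frac{3\kappa_1^2R_1}{8\pi}+O\big((\e\ell)^{1/2}\big)
 =R_1e_1'(R_1)+O\big((\e\ell)^{1/2}\big).
\]
Finally, replacing $R_1$ by $r_1$ changes the quotient $W$ by
$O(\e^{1/2}\ell)$. Thus $W=V_1+O(\e^{1/2}\ell)$, and (H3) completes the proof.
\end{proof}

\subsection{Global propagation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The initial state is separated around the height $0$. Apply
Proposition~\ref{prop:inside} to it, and let $Z(0)$ be the resulting height
$z_*$. By \eqref{eq:small} and \eqref{eq:in1}, $|Z(0)|\le d/2+C\e\le d$. By
\eqref{eq:in1} and \eqref{eq:in2}, the initial state is also separated around
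$Z(0)$, and $|\int\theta_{Z(0)}\omega_0|\le C\e$. Now solve
\[
 \dot Z=W(\omega_t,Z).
\]
As long as the denominator of $W$ is positive, the right side is continuous in
$t$ and smooth in $Z$. Along the solution, $\int\theta_{Z(t)}\omega_t$ is
constant.

Suppose that $\bz_t$ is separated around $Z(t)$ at some time $t$. Since $\cL$ is
conserved, Proposition~\ref{prop:inside} and Lemma~\ref{lem:speed} apply at that
time and give
\begin{equation}\label{eq:improved}
 \|\omega_t^o\|_*\le C\e\le\frac m2,\qquad|\dot Z(t)-V|\le C\e^{1/2}\ell\le\frac V4 .
\end{equation}
In particular, \eqref{eq:improved} holds at $t=0$. Both left sides are
continuous in $t$. Thus the supremum $T_*$ of the times $T$ for which $Z$ exists
on $[0,T]$ and satisfies \eqref{eq:boot} is positive.

Assume that $T_*<\infty$. Then $Z$ has a limit at $T_*$, and \eqref{S1} holds
there. So $Z$ extends beyond $T_*$, and \eqref{eq:boot} holds on $[0,T_*]$. By
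Proposition~\ref{prop:barrier}, $\bz_{T_*}$ is separated around $Z(T_*)$. Hence
\eqref{eq:improved} holds at $T_*$, and \eqref{eq:boot} persists for a longer
time. This contradicts the definition of $T_*$.

Therefore $\bz_t$ is separated around $Z(t)$ for all $t\ge0$. The estimates
\eqref{eq:c1}--\eqref{eq:c4} follow from Proposition~\ref{prop:inside},
Lemma~\ref{lem:speed} and \eqref{S2}. Negative times are covered by the symmetry
$(z,t)\mapsto(-z,-t)$, which preserves \eqref{eq:euler}, the hypotheses and the
equation for $Z$.
\end{proof}

\subsection{Proof of the persistence theorem}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $\tilde g_i=\zeta_{i,0}^{(r_i)}$, and let $\mu_i$ and $\tilde\mu_i$ be the
distribution functions of $g_i$ and $\tilde g_i$. On $\supp\zeta_{i,0}$ we have
$r/r_i=1+O(\e)$. Hence both $\mu_i(\lambda)$ and $\tilde\mu_i(\lambda)$ lie
between
\[
 (1-C\e)\,\mu_i((1+C\e)\lambda)\quad\text{and}\quad
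 (1+C\e)\,\mu_i((1-C\e)\lambda).
\]
Integrating in $\lambda$ gives $\|\tilde g_i-g_i\|_1\le C\e$. By \eqref{eq:p3},
$|\cP(\tilde g_i)-\cP(g_i)|\le C\e\ell$. Thus $(r_i,\tilde g_i,V)$ is a
reference configuration with a larger $M$, and its value of $\cF_0$ differs from
the original one by $O(\e\ell)$.

By \eqref{eq:F} and \eqref{eq:data},
\[
 E(\zeta_{i,0})=r_i\Big[\cP(\zeta_{i,0})+\frac{\kappa_i^2}{4\pi}(\ln8r_i-2)\Big]
 +O(\e\ell)=e_i(r_i)+O(\e\ell).
\]
Away from the diagonal, $G$ is smooth and even in $z-z'$. Hence, for $i\ne j$,
\[
 \iint G\zeta_{i,0}\zeta_{j,0}
 =\kappa_i\kappa_jG\big((r_i,0),(r_j,0)\big)+O(\e\ell).
\]
Finally, $VP(\omega_0)=V\sum_i\kappa_ir_i^2+O(\e\ell)$. Therefore
\begin{equation}\label{eq:initial}
 \cL(\omega_0)=\cF_0+O(\e\ell),
\end{equation}
and Theorem~\ref{thm:main} applies with a larger $M$.
\end{proof}

\section{Stable traveling waves}\label{sec:waves}

We first show that returning the tail to the cores increases $\cL$.

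\begin{lemma}\label{lem:move}
In the situation of Proposition~\ref{prop:inside}, let $\zeta_i^f$ be the
restriction of $\zeta_i$ to $\Pi\setminus B_{d/8}(r_i,z_*)$, and let
$\mu=\sum_i\|\zeta_i^f\|_*$. There is a state $\hat\bz$, supported in the balls
$\overline B_{d/8}(r_i,z_*)$, such that
\[
 \sum_i\|\hat\zeta_i-\zeta_i\|_*\le C\mu,\qquad
 \cL(\hat\omega)\ge\cL(\omega)+c\ell\mu .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:in1}, $\mu\le C\e$. The set $\{\zeta_i>0\}$ has $r\dd x$-measure
at most $C\e^2$. So, for $C_0$ large, we can rearrange $\zeta_i^f/r$ into the
part of $B_{C_0\e}(b_i)$ where $\zeta_i$ vanishes. Call the result
$\zeta_i^n/r$, and set $\hat\zeta_i=\zeta_i-\zeta_i^f+\zeta_i^n$. Let
$\omega^f=\sum_i\zeta_i^f$ and $\omega^n=\sum_i\zeta_i^n$, and define
\[
 \Psi(x)=\int G(x,x')(\omega-\omega^f)(x')\dd x'-\frac V2r^2 .
\]
Then
\begin{equation}\label{eq:move}
 \cL(\hat\omega)-\cL(\omega)=\int\Psi(\omega^n-\omega^f)+E(\omega^n)-E(\omega^f).
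\end{equation}
We claim that
\begin{equation}\label{eq:Psi}
 \Psi=\frac{3\kappa_ir_i}{8\pi}\,\ell+O(1)\qquad\text{on }B_{C_0\e}(b_i).
\end{equation}
By \eqref{eq:in2}, all but $C(\e\ell)^{1/2}$ of the $i$th circulation lies in
$B_{C\e}(b_i)$. By \eqref{eq:F} and the bound $\zeta_i\le Cr\e^{-2}$, this part
contributes $\kappa_ir_i\ell/(2\pi)+O(1)$ to $\Psi$. The rest of
$\omega-\omega^f$ contributes $O(1)$, by \eqref{eq:local} and \eqref{eq:p3}.
Together with \eqref{eq:Vlead}, this proves \eqref{eq:Psi}.

By \eqref{S2}, $\omega^f$ vanishes on all the balls $B_{d/8}(r_j,z_*)$. The
circulation outside the balls $B_{d/16}(r_j,z_*)$ is at most $C\e$. Hence
\eqref{eq:local} and \eqref{eq:p3} give $\Psi\le C-c\ell r^2$ on
$\supp\omega^f$. Finally, $E(\omega^n)\ge0$, and $E(\omega^f)\le C\mu$ by
\eqref{eq:p4}. Inserting these bounds in \eqref{eq:move} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
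Let $\mathcal R$ be the set of states supported in the balls
$\overline B_{d/4}(r_i,0)$. Identify a state with the tuple $(\zeta_i/r)$ in
$L^2(r\dd x)$. The weak closure $\overline{\mathcal R}$ is convex and weakly
compact, and its set of extreme points is $\mathcal R$; see
\cite{Burton87,Burton89}. The functional $\cL$ is weakly continuous on
$\overline{\mathcal R}$. It is strictly convex, since $E$ is the kinetic energy
up to a positive factor and the balls are disjoint. Thus $\cL$ attains its
maximum $\cL^*$, and every maximizer belongs to $\mathcal R$. Let $\cM$ be the
set of all axial translates of maximizers.

The state
\[
 \zeta_i=\frac r{r_i}\,g_i\Big(\frac{r^2-r_i^2}{2r_i},\,z\Big)
\]
belongs to $\mathcal R$. By \eqref{eq:BV}, its $i$th component is within $C\e$
of $g_i(\cdot-(r_i,0))$ in $L^1$. The computation that led to \eqref{eq:initial}
gives $\cL^*\ge\cF_0-C\e\ell$. The results above therefore apply to maximizers,
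with a larger $M$.

\smallskip\noindent\textbf{Proof of (i).}
Apply Lemma~\ref{lem:move} to a maximizer. A translate of $\hat\bz$ lies in
$\mathcal R$, so $\mu=0$. After translation by $-z_*$, the maximizer is
supported in the balls $\overline B_{d/8}(r_i,0)$, and
Proposition~\ref{prop:inside} gives the stated estimates.

Let $\varphi\in C_c^\infty(\Pi)$. The flow of the vector field
$r^{-1}(-\partial_z\varphi,\partial_r\varphi)$ preserves $r\dd x$, and for short
times it keeps the maximizer in $\mathcal R$. The derivative of $\cL$ along this
flow must vanish, which means that
\begin{equation}\label{eq:steady}
 \int\big(\bar u-(0,V)\big)\cdot\nabla\varphi\;\bar\omega\dd x=0 .
\end{equation}
Hence $\bar\omega(r,z-Vt)$ solves \eqref{eq:euler}.

\smallskip\noindent\textbf{Proof of (ii).}
Let $\bz_0^n$ be admissible data converging to $\bar\bz$ in $L^1$, and let
$t_n\in\R$ be arbitrary. It suffices to show that the distance from
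$\bz^n_{t_n}$ to $\cM$ tends to zero along a subsequence.

The profiles of $\bz^n_0$ converge to the $g_i$ in $L^1$, and
$\cL(\omega^n_{t_n})=\cL(\omega_0^n)\to\cL^*$. For large $n$,
Theorem~\ref{thm:main} applies with these profiles, so $\bz^n_{t_n}$ is
separated. After an axial translation, Lemma~\ref{lem:move} gives tuples
$\hat\bz^n$, supported in the balls $\overline B_{d/8}(r_i,0)$, with
\[
 \cL(\hat\omega^n)\ge\cL^*-o(1)+c\ell\mu_n .
\]
Since the profiles converge, the $L^1$ distance from $\hat\bz^n$ to $\mathcal R$
tends to zero. A subsequence therefore converges weakly to some
$\hat\bz\in\overline{\mathcal R}$. By weak continuity, $\hat\bz$ is a maximizer
and $\mu_n\to0$. As $\hat\bz\in\mathcal R$, the $L^2(r\dd x)$ norms converge
too, so the convergence is strong. Hence the translates of $\bz^n_{t_n}$
converge to $\hat\bz$ in $\|\cdot\|_*$.

\smallskip\noindent\textbf{Proof of (iii).}
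For a maximizer we have $\omega^f=0$, so \eqref{eq:Psi} holds with
$\Psi=\bar\psi-Vr^2/2$. By \eqref{eq:Vlead} and (H1),
$\kappa_Nr_N-\kappa_1r_1\ge c$. Take a portion of $\bar\zeta_1$ inside
$B_{C_0\e}(b_1)$ with small circulation $\nu$. Rearrange it into the part of
$B_{C_0\e}(b_N)$ where $\bar\omega$ vanishes, and call the result $\omega'$. By
convexity,
\[
 \cL(\omega')-\cL(\bar\omega)\ge\int\Psi(\omega'-\bar\omega)\ge c\ell\nu,
 \qquad P(\omega')-P(\bar\omega)=O(\nu).
\]
To restore the impulse, push $\omega'$ forward by
$(r,z)\mapsto(\sqrt{r^2+\beta},z)$. This map preserves $r\dd x$ and adds
$\beta\sum_i\kappa_i$ to $P$, so a suitable $\beta=O(\nu)$ does the job. Along
this family, the derivative of $\cL$ with respect to $\beta$ is
$\frac12\int(u_z-V)\omega$. This quantity vanishes at $\bar\omega$, by
\eqref{eq:steady} with $\varphi=z$ near $\supp\bar\omega$. It is also continuous
under bounded $L^1$ convergence with supports in a fixed compact set. At fixed
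$\e$, the correction therefore changes $\cL$ by $o(\nu)$ as $\nu\to0$. For small
$\nu$ we obtain a rearrangement with the same impulse and larger energy, and it
tends to $\bar\omega$ in $L^1$.
\end{proof}

\section{Further discussion}\label{sec:discussion}

\subsection{The smallness threshold}

The energy estimates of Section~\ref{sec:energy} do not require an energy gap as
small as $\e\ell$. The restriction comes from the barriers, and it is related to
the symmetry axis. A piece of the wake with circulation $\mu$ and
$\omega/r\sim\e^{-2}$ could gather near the axis into a ring of radius
$(\mu\e^2)^{1/3}$. Its speed would be of order $(\mu/\e)^{2/3}$, in agreement
with \eqref{eq:p1}. Once $\mu\gg\e\ell^{3/2}$, such a ring is faster than the
bound state, and we see no reason for Proposition~\ref{prop:front} to remain
true. This heuristic suggests that the power of $\e$ in our threshold is the
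natural one for a barrier argument. We do not know whether
Theorem~\ref{thm:one} itself fails for larger gaps.

\subsection{Bounded planar domains}

Our barriers let the surrounding fluid pass through them in one direction for
all time. This is possible only because the domain has infinite volume. In a
bounded domain, incompressibility rules out such a barrier, and shed filaments
keep returning. The all-time problem for like-signed planar vortices with
comparable cores, as posed in \cite{CW}, therefore remains open.
Theorem~\ref{th:dummy}(iii) shows only that failure of the variational criterion
does not by itself imply instability.

\makeatletter
\AtBeginDocument{}
\makeatother

\makeatletter
\def\@currentlabel{1.3}\label{th:dummy}
\makeatother

\end{document}
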